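\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{condition}{Condition}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\hM}{\widehat M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Bohigas--Giannoni--Schmit conjecture for\\
almost every rough perturbation of a cat map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

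\begin{abstract}
We prove the Bohigas--Giannoni--Schmit conjecture for almost every member of a
Gaussian family of area-preserving Anosov diffeomorphisms of the two-torus.
The maps are close to a cat map, have H\"older continuous derivatives with a
small exponent, and do not depend on Planck's constant. They are quantized by
Weyl's rule. For almost every map, the empirical distribution of the level
spacings converges in the semiclassical limit to that of the Circular Unitary
Ensemble. No average over maps or over Planck's constant is taken.

The proof controls the resolvent up to times close to the Heisenberg time. It
also shows that all eigenvectors are delocalized in phase space and that the
quantum variance decays like a power of Planck's constant.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The conjecture of Bohigas, Giannoni and Schmit \cite{BGS} is a basic open
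problem of quantum chaos. It predicts that if a classically chaotic system is
held fixed while Planck's constant tends to zero, then the spacings of its
quantum levels are distributed like those of a large random matrix. There are
exceptions, such as the quantized cat maps \cite{HB,Kea}, so the prediction
concerns typical systems. For nonlinear perturbations of cat maps it is well
supported by numerics \cite{BO,KM}. Periodic orbit theory explains it
\cite{Ber,SR,MHBHA}, but has not been made rigorous. The obstacle is one of
time scales. If the Hilbert space has dimension $N$, semiclassical expansions
are under control for times of order $\log N$, whereas level spacings are
decided at times of order $N$.

Quantum graphs were proposed as a simpler testing ground \cite{KS}; see
\cite{BG} for the present situation. Pako\'nski, \.Zyczkowski and Ku\'s
\cite{PZK} obtained graphs from chaotic interval maps and observed random
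matrix statistics for them. Berkolaiko, Keating and Smilansky \cite{BKS}
proved that these graphs are quantum ergodic. They showed that the diagonal
approximation to a majorant of the quantum variance is exact up to a
logarithmic time, and identified the off-diagonal terms as the difficulty in
going further. Shou's local Weyl law \cite{Sho} and the general rate of
quantum ergodicity for maps \cite{Sch} also live on the logarithmic scale.
Ingremeau and Vogel \cite{IV} obtained improved eigenfunction bounds in
negative curvature by adding a random perturbation that depends on Planck's
constant. Universality itself is known for many ensembles of random matrices,
recently including random regular graphs \cite{BH,HHW,OAI}, but there the
system is redrawn for each $N$. As far as we know, it has not been proved in
the semiclassical limit of any fixed chaotic Hamiltonian system.

We prove it here for almost every system in a family. Let $M$ be a cat map,
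let $H_0$ be a smooth function on the torus, and for $j\ge1$ let $H_j$ be a
Gaussian trigonometric polynomial of degree $2^j$ and size $2^{-(2+\alpha)j}$,
where $\alpha>0$ is small. If $\phi_j$ is the time-one flow of $H_j$ and the
$H_j$ are small enough, then
\begin{equation}\label{eq:model}
  \Phi=\cdots\circ\phi_2\circ\phi_1\circ\phi_0\circ M,\qquad
  U_N=\cdots e^{-2\pi iN\Op(H_1)}e^{-2\pi iN\Op(H_0)}\hM
\end{equation}
are an Anosov diffeomorphism and its Weyl quantization. The map $\Phi$ is
drawn once and then kept fixed. For a unitary $N\times N$ matrix $U$ with
ordered eigenphases $\theta_j$, extended by $\theta_{j+N}=\theta_j+2\pi$, put
\[
  s_j=\frac N{2\pi}(\theta_{j+1}-\theta_j),\qquad
  P_f(U)=\frac1N\sum_{j=1}^Nf(s_j,\dots,s_{j+r-1}).
\]
We show that for almost every $\Phi$, for all $r$ and all bounded continuous
$f$,
\begin{equation}\label{eq:main}
  \lim_{N\to\infty}P_f(U_N)=P_f^{\rm CUE}.
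\end{equation}
The right-hand side is the corresponding limit for Haar unitary matrices, that
is, the mean of $f$ over $r$ consecutive gaps of the sine process. We also
show that the Husimi density of every eigenvector is at most $N^{C\alpha}$,
and that the quantum variance of a smooth observable is $O(N^{-c})$.

Our starting point is the setting of \cite{BKS}, in which a propagator is a
fixed unitary matrix times a diagonal matrix of random phases. Here the bonds
are replaced by Planck cells. The phases are supplied, for each $N$, by one of
the factors in (\ref{eq:model}), whose wavelength slightly exceeds the Planck
length. We estimate the off-diagonal terms without enumerating them, by
Gaussian integration by parts in the resolvent. This bounds the variance
majorant at times $N^{1-\delta}$. A second factor, of much shorter wavelength,
is then compared with a small GUE matrix.

Several ideas are borrowed. The equation for the squared resolvent entries is
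modelled on \cite{EKYY}, and recursive moment estimates are standard in random
matrix theory \cite{HKR}. The use of quantum ergodicity to insert a GUE
component comes from work on band matrices \cite{XYYY}. Our short time bound
is a hyperbolic dispersion estimate in the sense of \cite{AN}, and relaxation
of noisy quantum maps was studied in \cite{FNW}. The two substantial results
that we quote without proof are exponential mixing for Anosov maps and the
universality of Dyson Brownian motion \cite{LSY}.

Sections 2 and 3 describe the quantization and the random maps. Section 4
treats short trajectories. The diagonal and off-diagonal terms are the subject
of Sections 5 and 6. The results on eigenvectors are deduced in Section 7, and
(\ref{eq:main}) in Section 8. Section 9 comments on the limits of the method.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quantum maps}

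We recall the standard construction \cite{HB,BDB}. For $l\in\Z^2$ let $T_l$
act on $\ell^2(\Z/N\Z)$ by $(T_l\psi)(q)=e^{i\pi l_1(2q+l_2)/N}\psi(q+l_2)$.
Then $T_l^*=T_{-l}$ and $T_nT_lT_n^*=e^{2\pi i\,n\wedge l/N}T_l$, where
$n\wedge l=n_2l_1-n_1l_2$. As $l$ runs over the residues modulo $N$, the $T_l$
form an orthonormal basis for the inner product $\tr X^*Y$, where
$\tr=N^{-1}\Tr$. The Weyl quantization of $f=\sum\hat f(l)e^{2\pi il\cdot x}$
is $\Op(f)=\sum\hat f(l)T_l$.

We fix a matrix $M\in SL_2(\Z)$ with spectral radius $\mu>1$, such that the
product of the entries in each row is even. There is then a unitary $\hM$ with
$\hM^*\Op(f)\hM=\Op(f\circ M)$.

It is convenient to measure distances in Planck lengths. We therefore dilate
the torus to $\T_N=\R^2/\sqrt N\Z^2$, and identify functions and maps on the
two tori. The flow of $H$ becomes the flow of $NH$ on $\T_N$. The coherent
state $e_x$, $x\in\T_N$, is the periodization of the Gaussian wave packet
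$\varphi_x\in L^2(\R)$ with $\hbar=1/2\pi$. It has norm $1+O(e^{-cN})$, and
\begin{equation}\label{eq:coh}
  \Pi_x:=e_xe_x^*=\frac1N\sum_{l\in\Z^2}e^{-\pi|l|^2/2N}
  e^{-2\pi il\cdot x/\sqrt N}T_l,\qquad \int_{\T_N}\Pi_x\,dx=I.
\end{equation}
Periodization intertwines $\Op(f)$ and $\hM$ with the Weyl and metaplectic
operators on the line. Matrix elements between coherent states on the torus
are sums, over the period lattice and with phases, of those on the line. The
operator $T_l$ moves coherent states by a vector $l^\perp/\sqrt N$ of length
$|l|/\sqrt N$.

For a matrix $B$ we write $[B](x,y)=|\ip{e_x}{Be_y}|$. By (\ref{eq:coh}),
$[BB']$ is at most the composition of the kernels $[B]$ and $[B']$, and
$\iint[B]^2=\|B\|_2^2$, the squared Hilbert--Schmidt norm. Let
$\langle x\rangle=(1+|x|^2)^{1/2}$, and let $k$ be the probability density on
$\T_N$ obtained by periodizing and normalizing $\langle x\rangle^{-3}$. Then
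$k(x)\asymp\langle x\rangle^{-3}$ in terms of the distance on $\T_N$, and
$k*k\le Ck$.

Part (a) of the next lemma is a version of a wave packet estimate of Koch and
Tataru \cite{KT}.

\begin{lemma}\label{lem:packet}
(a) There are absolute constants $\nu_0,C$ with the following property. Let
$a_s$ be a time-dependent real Hamiltonian on $\T_N$ with
$\int\max_{2\le|\nu|\le\nu_0}\|\partial^\nu a_s\|_\infty\,ds\le1$. If $\phi$ is
its flow and $W$ is the propagator of $2\pi\Op(a_s)$, then
$[W](x,y)\le Ck(x-\phi y)$.

(b) For $r\ge1$, $[\hM^r](x,y)\le C\mu^{r/2}\int k(x-M^rz)k(z-y)\,dz$, where
$C$ depends only on $M$.
\end{lemma}

\begin{proof}
It suffices to work on the line. For (a), let $y_s$ be the trajectory of $y$.
After translation by $-y_s$ and removal of a scalar phase, the evolved packet
solves the Schr\"odinger equation with initial state $\varphi_0$ and symbol
$a_s(y_s+z)-a_s(y_s)-z\cdot\nabla a_s(y_s)$. The gradient of this symbol is
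$z$ times an average of Hessians of $a_s$. By the Calder\'on--Vaillancourt
theorem, the commutator of its quantization with a monomial of degree $n\le3$
in position and momentum is a combination of monomials of degree at most $n$,
with operator coefficients of norm $O(\max_\nu\|\partial^\nu a_s\|_\infty)$.
Gronwall's inequality now bounds all these monomials applied to the solution,
which gives (a).

For (b), Moyal's identity gives
\[
  |\ip{\varphi_x}{\hM^r\varphi_y}|^2
  =4\int e^{-2\pi|x-M^rz|^2-2\pi|z-y|^2}dz=c_re^{-2Q(x,y)},
\]
where $Q$ is a quadratic form and $c_r\asymp\mu^{-r}$. With $\pi$ in place of
$2\pi$ the same expression equals $2c_re^{-Q}$. Taking square roots gives (b).
\end{proof}

We use the following conventions. The parameter $\alpha>0$ is smaller than an
absolute constant, and $N$ is large. We write $a\lesssim b$ if
$a\le N^{C\alpha}b$ for large $N$, with an \emph{absolute} constant $C$. This
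notation absorbs logarithms and all constants independent of $N$. A statement
holds \emph{with overwhelming probability} (w.o.p.) on an event $\Omega$ if
the probability that $\Omega$ occurs and the statement fails is
$O(N^{-\infty})$. Our quantities depend on parameters such as $x,y$ with
polynomial Lipschitz constants, so a union bound over a fine net makes such
statements simultaneous in the parameters. Finally, a centred Gaussian
Hermitian matrix satisfies \cite{Tro}
\begin{equation}\label{eq:tropp}
  \|Y\|\le\|\E Y^2\|^{1/2}\log N\qquad\text{w.o.p.}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quantum maps obtained from random Hamiltonians}

Fix $\eps>0$, a smooth real function $H_0$ on the unit torus, and a smooth,
real, even function $\chi\not\equiv0$ supported in the unit disc. For $j\ge1$
let
\[
  H_j(x)=\eps\,2^{-(3+\alpha)j}\sum_{n\in\Z^2}\chi(2^{-j}n)\,g_{j,n}\,
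  e^{2\pi in\cdot x}.
\]
The $g_{j,n}$ are standard complex Gaussian variables (real if $n=0$),
independent except that $g_{j,-n}=\overline{g_{j,n}}$. By Bernstein's
inequality and a union bound, the estimate
\begin{equation}\label{eq:size}
  \|H_j\|_\infty\le j\,2^{-(2+\alpha)j}
\end{equation}
fails with probability $O(e^{-cj^2})$. Almost surely it holds for all large
$j$, and both products in (\ref{eq:model}) converge. The map $\Phi$ is an
area-preserving diffeomorphism of class $C^{1+\alpha'}$ for every
$\alpha'<\alpha$.

\begin{condition}\label{cond:small}
The perturbation is small:
$\|H_0\|_{C^2}+\sum_{j\ge1}4^j\|H_j\|_\infty\le\eps_0$, where
$\eps_0=\eps_0(M,\alpha)>0$ is chosen in Section~\ref{sec:short}.
\end{condition}

Under this condition $\Phi$ is $C^1$-close to $M$, and hence Anosov. If
$\|H_0\|_{C^2}<\eps_0$, the condition has positive probability, which tends to
one as $\eps\to0$.

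\begin{remark}
The map $\Phi M^{-1}$ is the time-one flow of the Hamiltonian equal to
$2^{j+1}H_j$ during the time interval $[1-2^{-j},1-2^{-j-1})$. The matrix
$U_N\hM^{-1}$ solves the corresponding Schr\"odinger equation with
$\hbar=1/2\pi N$. Thus nothing is added to the system in quantizing it.
\end{remark}

Put $V_j=2\pi N\Op(H_j)$. Given $N$, choose $j_0$ so that
\[
  d:=2^{-j_0}\sqrt N\in[N^{\alpha/3},2N^{\alpha/3}).
\]
Let $D=e^{-iV_{j_0}}$. Let $W_-$ be the ordered product of the $e^{-iV_j}$
with $j<j_0$, and $W_+$ the product of those with $j>j_0$ and $2^j\le\sqrt N$.
We study matrices
\begin{equation}\label{eq:U}
  U=S_+W_+DW_-\hM S_- .
\end{equation}

\begin{condition}\label{cond:S}
The matrices $S_\pm$ are unitary, do not depend on $H_{j_0}$, and satisfy
$[S_\pm-I](x,y)\le N^{-\alpha/3}k(x-y)$.
\end{condition}

The next lemma shows that $U_N$ has this form, with $S_-=I$.

\begin{lemma}\label{lem:rough}
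W.o.p.\ the ordered product of the $e^{-iV_j}$ over any range of indices with
$2^j>\sqrt N$ satisfies Condition~\ref{cond:S}. The same is true if one $V_j$
is replaced by a matrix distributed as $cV_j$, $|c|\le1$.
\end{lemma}

\begin{proof}
We have $[T_n](x,y)\le Ce^{-|x-y-n^\perp/\sqrt N|^2}$. If $\sqrt N<2^j\le N$
and $w=2^j/\sqrt N$, the Gaussian variable $\ip{e_x}{V_je_y}$ therefore has
standard deviation at most
\[
  C2^{-\alpha j}w^{-3}e^{-c(|x-y|-w)_+^2}\le CN^{-\alpha/2}k(x-y).
\]
If $2^j>N$, it is at most $CN^{1/2}2^{-(2+\alpha)j}\le CN^{-\alpha}k(x-y)$. By
(\ref{eq:size}), the $V_j$ with $2^j>N^{10}$ have total norm $O(N^{-8})$.
Hence $\sum_j[V_j]\le N^{-\alpha/2}(\log N)^3k$ w.o.p. Expand the exponentials
and use $k*k\le Ck$.
\end{proof}

Until Theorem~\ref{thm:vectors} we freeze everything except $H_{j_0}$. The
frozen data are assumed to satisfy Conditions~\ref{cond:small} and
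\ref{cond:S}, and (\ref{eq:size}) for $j>j_0$. Probabilities refer to the
standard real Gaussian vector $g$ formed from the coefficients of $H_{j_0}$.

Regard $v=NH_{j_0}$ as a field on $\T_N$, so that $D=e^{-2\pi i\Op(v)}$. It is
stationary, has variance $\gamma\asymp N^{\alpha/3+2\alpha^2/3}$, and its
covariance decays rapidly on the scale $d$. Since
$\sqrt\gamma/d\asymp N^{-\alpha/6+\alpha^2/3}$,
\begin{equation}\label{eq:grad}
  \|\partial^\nu v\|_\infty=O(N^{-\alpha/7})\qquad(|\nu|\ge1),
\end{equation}
w.o.p.\ and in every moment. Thus $D$ contributes large phases but hardly
moves wave packets. Indeed, under (\ref{eq:size}) all the flows $\phi_j$ with
$j\ge j_0$ together move points of $\T_N$ by $o(1)$. Let
$\Phi_N=\phi_{j_0-1}\cdots\phi_0M$, a map that does not depend on $g$. By
Lemma~\ref{lem:packet} and Bernstein's inequality, w.o.p.
\begin{equation}\label{eq:onestep}
  [S_+W_+D^s]\le Ck(x-y),\qquad
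  [W_-\hM S_-]+[U]\le Ck(x-\Phi_Ny),
\end{equation}
where $D^s=e^{-isV_{j_0}}$, $0\le s\le1$.

We also need derivatives with respect to $g$ that are localized in phase
space. If $a_ng_{j_0,n}$ are the Fourier coefficients of $v$, set
$\beta_c(x)=N^{-1/2}\sum_na_ne^{2\pi in\cdot(x-c)/\sqrt N}$ for $c\in\T_N$. Let
$\partial_c$ be the derivative with respect to $v$ in the direction $\beta_c$.
Then
\[
  \sum_i\partial_{g_i}\otimes\partial_{g_i}
  =\int_{\T_N}\partial_c\otimes\partial_c\,dc .
\]
By Poisson summation, $\beta_c$ is a rapidly decaying bump of width $d$ and
height $O(\sqrt\gamma/d)$, centred at $c$. Duhamel's formula and
(\ref{eq:onestep}) give
\begin{equation}\label{eq:Bc}
  \partial_cU=B_cU,\qquad [B_c](x,y)\lesssim k(x-c)k(c-y)\quad\text{w.o.p.}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Short trajectories}\label{sec:short}

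For short times we bound quantum amplitudes by a classical motion with random
jumps. For $\xi=(\xi_0,\dots,\xi_t)\in(\R^2)^{t+1}$, let $\Phi_\xi$ be the map
$z\mapsto z_t$, where $z_0=z+\xi_0$ and $z_i=\Phi_N(z_{i-1})+\xi_i$.

\begin{definition}
A \emph{majorant of time} $t\ge0$ is a kernel
\[
  b_t(x,y)=\mu^{t/2}\,\E_\xi\int k(x-\Phi_\xi z)\,k(z-y)\,dz,
\]
where $\xi$ has any probability law not depending on $g$.
\end{definition}

The composition of majorants of times $t$ and $t'$ is a majorant of time
$t+t'$. Convolution with $k$ on either side preserves the class. The symbol
$b_t$ may denote different majorants in different places.

\begin{lemma}\label{lem:short}
Let $a,t\ge0$ and $\mu^{a+t}\le N^{1/20}$. Then $[U^t]\lesssim b_t$ w.o.p.,
for some majorant. All majorants have the following properties.
\begin{enumerate}
\item $\int b_t\,dx=\int b_t\,dy=\mu^{t/2}$ and $b_t\lesssim\mu^{-t/2}$.
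\item If $t\ge1$, then $\int b_t(c+z,c)\,dc\lesssim\mu^{t/2}$ for every $z$.
\item If $t\ge1$, then $\int b_a(x,c)\,b_t(c,c)\,dc\lesssim\mu^{-(a+t)/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $r$ and move all factors $\hM$ in $U^r$ to the right. The conjugates of
$S_\pm-I$ have kernels at most $C_rN^{-\alpha/3}k$. The other factors form the
propagator of the Hamiltonians $H_j\circ M^{-i}$, with $i<r$ and
$2^j\le\sqrt N$. If $\eps_0$ is small in terms of $r$,
Lemma~\ref{lem:packet}(a) applies to this propagator, and its flow has
bi-Lipschitz constant at most 2. With part (b) of that lemma we get
$[U^r]\le C_0b_r$, where $C_0$ does not depend on $r$. Choose $r$ so that
$C_0\le\mu^{\alpha r}$. Splitting $t$ into blocks of length $r$, and using
(\ref{eq:onestep}) for the remainder, gives $[U^t]\lesssim b_t$.

Now decrease $\eps_0$ so that the derivative of $\Phi_N$ preserves a narrow
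cone about the unstable direction of $M$, expands it by at least
$\mu^{1-\alpha}$, and has norm at most $\mu^{1+\alpha}$ in the eigencoordinates
$(z_u,z_s)$ of $M$. For every $\xi$, the lifts of $\Phi_\xi^{\pm1}$ to the plane
then have Lipschitz constants $\lesssim\mu^t$, and
\[
  |\partial(\Phi_\xi z)_u/\partial z_u|\gtrsim\mu^t,\qquad
  |\det(I-\Phi_\xi')|\gtrsim\mu^t\quad(t\ge1).
\]
In particular, the image of a disc of radius $N^{1/4}$ has diameter
$o(\sqrt N)$, so on such a disc we may compute in the plane. It is enough to
treat a fixed $\xi$.

The integrals in part 1 follow from area preservation. In the integral
defining $b_t$, the region $|z-y|>N^{1/4}$ contributes $O(N^{-3/4})$. For a
suitable lift of $x$, the rest is at most
$C\int\langle(x-\Phi_\xi z)_u\rangle^{-3}\langle(z-y)_s\rangle^{-3}dz
\lesssim\mu^{-t}$. This proves part 1.

Absorbing the last $k$ into $\xi_0$, we can write
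$b_t(x,y)=\mu^{t/2}\E_\xi k(x-\Phi_\xi y)$. For $t\ge1$ the map
$c\mapsto c-\Phi_\xi c$ is a covering of the torus of degree
$|\det(I-M^t)|\le4\mu^t$. Changing variables gives part 2. The lift of this
covering is injective, so the same change of variables shows that
\begin{equation}\label{eq:disc}
  \int_{|c-c_0|\le N^{1/4}}b_t(c,c)\,dc\lesssim\mu^{-t/2}
  \qquad\text{for every }c_0 .
\end{equation}
For part 3, fix the jumps $\xi$ in $b_a$ and take $c_0=\Phi_\xi^{-1}x$. Inside
the disc use (\ref{eq:disc}) and $b_a\lesssim\mu^{-a/2}$. Outside it, the
integral of $b_a(x,\cdot)$ is $\lesssim\mu^{3a/2}N^{-1/4}\le\mu^{-a/2}$, while
$b_t\lesssim\mu^{-t/2}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Diagonal terms}

On a graph, the diagonal approximation amounts to drawing new phases at every
time step, which produces the classical Markov chain. Its counterpart here is
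the iteration of the second of the maps
\[
  \cD X=\E\,D^*XD,\qquad \cE X=\E\,U^*XU .
\]
Both preserve positivity, the trace and the identity, and neither increases
$\|\cdot\|_2$. We first show that they remove long-range coherence. Put
\[
  \|X\|_*=\iint\langle x-y\rangle^{1/2}[X](x,y)\,dx\,dy .
\]

\begin{lemma}\label{lem:dephase}
We have $\|\E D\|=O(N^{-\infty})$, and $[\cD X](x,y)=O(N^{-\infty})\|X\|$ for
$|x-y|\ge Cd$. If $X\ge0$, then $\|\cE X\|_*\lesssim\Tr X$.
\end{lemma}

\begin{proof}
Write $De_y=e^{-2\pi iv(y)}\exp(-2\pi i\Op(v-v(y)))\,e_y$. The symbol $v-v(y)$
vanishes at $y$. By (\ref{eq:grad}), each application of its quantization
gains a factor $N^{-\alpha/7}$ in the Schwartz seminorms centred at $y$.
Taylor's formula for the unitary exponential therefore gives, for every fixed
$n$,
\[
  De_y=e^{-2\pi iv(y)}p_y(g)+O(N^{-n\alpha/7})
\]
in mean square. Here $p_y$ is a vector-valued polynomial of degree less than
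$n$, with coefficients bounded by a power of $N$. A Gaussian integral of such
a polynomial against $e^{i\zeta}$, where $\zeta$ is linear in $g$, contains
the factor $e^{-\E\zeta^2/2}$. Both $v(y)$ and, for $|x-y|\ge Cd$, the
difference $v(x)-v(y)$ have variance at least $\gamma\ge N^{\alpha/3}$. This
proves the first two statements.

If $X\ge0$, then $2[\cD X](x,y)\le[\cD X](x,x)+[\cD X](y,y)$. Hence
$\|\cD X\|_*\le Cd^{5/2}\Tr X$. By (\ref{eq:onestep}), conjugation by
$W_-\hM S_-$ is bounded in $\|\cdot\|_*$, because $\Phi_N$ is bi-Lipschitz and
$\int\langle x\rangle^{1/2}k\le C$. The last statement follows.
\end{proof}

\begin{lemma}\label{lem:mix}
Let $T=\lceil N^{11\alpha}\rceil$. For almost every realization satisfying
Condition~\ref{cond:small} and all large $N$, the bound
\begin{equation}\label{eq:mix}
  \|\cE^TX-(\tr X)I\|_2\le N^{-10}\|X\|_2
\end{equation}
holds for all $X$ and all $S_\pm$ satisfying Condition~\ref{cond:S}.
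\end{lemma}

\begin{proof}
Since $v$ is stationary, $\cD$ commutes with conjugation by each $T_n$. Hence
$\cD T_l=\nu_lT_l$. We take $l$ to be a shortest representative modulo $N$. By
Lemma~\ref{lem:dephase}, $|\nu_l|\le1/2$ if $|l|\ge Cd\sqrt N$. The identity
\[
  2-2|\nu_l|=\min_\theta N^{-1}\E\|T_l^*DT_l-e^{i\theta}D\|_2^2
\]
and the triangle inequality give $1-|\nu_{nl}|\le n^2(1-|\nu_l|)$ for positive
integers $n$. Therefore
\begin{equation}\label{eq:gap}
  1-|\nu_l|\ge N^{-3\alpha}\qquad\text{if }|l|\ge N^{1/2-\alpha}.
\end{equation}

For lower frequencies we use an Egorov property. Let $f$ be a trigonometric
polynomial of degree at most $N^{1/2-\alpha}$, and let $O_f=\int f(x)\Pi_x\,dx$.
Then $\|O_f\|_2=(1+o(1))\|f\|_2$, the last norm being taken on $\T_N$. Suppose
that $S$ is unitary and $[S]\le Ck(x-\Psi y)$, with $\Psi$ area-preserving. By
(\ref{eq:coh}),
\begin{align}
  \int\|S^*O_fSe_y-f(\Psi y)e_y\|^2dy
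  &\le\iint|f(x)-f(\Psi y)|^2[S]^2\,dx\,dy\notag\\
  &\le C\|\nabla f\|_2^2\int|z|^2k(z)^2dz\le CN^{-2\alpha}\|f\|_2^2 .
  \label{eq:egorov}
\end{align}

Let $n=\lceil\log^2N\rceil$. Suppose that $\tr X=0$, $\|X\|_2=1$ and
$\|\cE^{n+1}X\|_2\ge1-N^{-10\alpha}$. Put $Q=S_+W_+$ and $X_i=Q^*(\cE^iX)Q$, so
that $\|\cD X_i\|_2=\|\cE^{i+1}X\|_2$. By (\ref{eq:gap}), for $i\le n$ we have
$\|X_i-O_{f_i}\|_2\le N^{-\alpha}$, with $f_i$ as above, of mean zero and norm
$1+o(1)$. Moreover $X_{i+1}=\E\,S^*X_iS$, where $S=Q^*UQ$.

Let $\Phi$ be the map of the given realization, which we hold fixed while
averaging over $g$. It is within $o(1)$ of $\Phi_N$, so
$[S]\le Ck(x-\Phi y)$ w.o.p. Apply (\ref{eq:egorov}) to $(S,f_i)$ and to
$(I,f_{i+1})$. Since $\int\|Be_y\|^2dy=\|B\|_2^2$, we obtain
$\|f_{i+1}-f_i\circ\Phi\|_2\le CN^{-\alpha}$. Thus
$|\ip{f_n}{f_0\circ\Phi^n}|\ge1/2$.

On the other hand, an area-preserving $C^{1+\alpha'}$ Anosov diffeomorphism of
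the unit torus is exponentially mixing: for mean-zero $f,h$ one has
$|\int\bar h\,f\circ\Phi^n|\le Ce^{-cn}\|f\|_{C^1}\|h\|_{C^1}$ \cite{Bow,Bal}.
By Bernstein's inequality, $|\ip{f_n}{f_0\circ\Phi^n}|\le CN^2e^{-cn}$. This is
a contradiction for large $N$. Hence $\cE^{n+1}$ has norm at most
$1-N^{-10\alpha}$ on traceless matrices, and (\ref{eq:mix}) follows by
iteration.
\end{proof}

The conclusion (\ref{eq:mix}) involves only the frozen data. From now on we
assume that they satisfy it. All subsequent bounds are uniform in such data.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Off-diagonal terms}

Fix $\kappa\in[C_1\alpha,10^{-3}]$, where $C_1$ is a large absolute constant,
and set
\begin{equation}\label{eq:par}
  \La=N^{-\kappa},\qquad \eta=N^{-1}\La^{-9/4},\qquad
  m=\lceil\log_\mu(1/\La)\rceil,\qquad L=4m .
\end{equation}
Lemma~\ref{lem:short} applies up to time $2L$. For $|z|\le1-\eta$ let
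\[
  A=zU,\qquad G=(I-A)^{-1},\qquad R=A^LG=\sum_{t\ge L}A^t .
\]
The matrix $R$ collects all long trajectories. Our aim is to show that
$\sup[R]\le\La$. We assume a slightly weaker bound and improve it. Let
$\Omega_a$ be the event $\sup[R]\le a\La$, and write
$b=\sum_{t=0}^Lb_t$ and $b^+=\sum_{t=1}^Lb_t$.

By (\ref{eq:Bc}),
\[
  \partial_cR=GB_cR+\sum_{1\le t<L}RB_cA^t
  +\sum_{s,t<L\le s+t}A^sB_cA^t .
\]
The last sum has kernel $\lesssim\mu^{-L/2}\le\La^2$. So w.o.p.\ on $\Omega_4$,
\begin{equation}\label{eq:dR}
  [\partial_cR](x,y)\lesssim\La\bigl(\La+b(x,c)+b(c,y)\bigr).
\end{equation}
By Lemma~\ref{lem:short}, the functions $b(x,\cdot)$ and $b(\cdot,y)$ have
$L^2$ norms $\lesssim1$. We call a function of $c$ a \emph{weight} if it has
the form $\La+w(c)$ with $w\ge0$ and $\|w\|_2\le1$. Weights may be random.

Let $g'$ be a second standard Gaussian vector, with $\E g_i'g_j=\rho\delta_{ij}$
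and $0\le\rho\le1$. Primes denote matrices built from $g'$ and derivatives with
respect to $g'$. One more time step in (\ref{eq:dR}) gives
\begin{equation}\label{eq:dR'}
  [A'\partial_cR](x,y)\lesssim\La\bigl(\La+b^+(x,c)+b(c,y)\bigr).
\end{equation}
The next lemma bounds the cost of redrawing the phases at one time step. For a
function $F(g',g)$, let $\bar F(g)$ be its Gaussian average in the first
argument.

\begin{lemma}\label{lem:stein}
Let $Z(g)$ and $F(g',g)$ be smooth, and bounded together with their first two
derivatives by a power of $N$. Let $N^{-1}\le\zeta,\delta\le2$ and
$a\in\{2,3\}$. Suppose that w.o.p.\ on $\Omega_{a+1}$, uniformly in $\rho$,
\begin{enumerate}
\item[(i)] $|Z-F(g,g)+\bar F(g)|\lesssim\zeta\delta$, and
  $|\partial_cZ|\lesssim\zeta\times(\text{a weight})$;
\item[(ii)] $h(c)=|\partial_c'F|$ satisfies
  $\La\|h\|_1+\|h\|_2\lesssim\zeta\delta$;
\item[(iii)] $\int|\partial_c\partial_c'F|\,dc\lesssim\zeta\delta$.
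\end{enumerate}
Then $|Z|\lesssim\zeta\sqrt\delta$ w.o.p.\ on $\Omega_a$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be the function of $\sup[R]/\La$ which is $1$ below $a$, is $0$
above $a+1$, and is linear in between. Wherever $\sup[R]$ is differentiable in
$g$, its gradient is that of $[R](x,y)$ at a maximizing point. By
(\ref{eq:dR}), $|\partial_c\vartheta|$ is therefore $\lesssim$ a weight.

For bounded Lipschitz $\Psi(g)$, differentiation in $\rho$ and Gaussian
integration by parts give
\[
  \E\bigl[(F(g,g)-\bar F(g))\Psi\bigr]
  =\int_0^1\E\int\bigl(\Psi\,\partial_c\partial_c'F
  +\partial_c'F\,\partial_c\Psi\bigr)\,dc\,d\rho .
\]
Take $\Psi=\vartheta^{2p}\bar Z|Z|^{2p-2}$. The integral of $h$ against a
weight is at most $\La\|h\|_1+\|h\|_2$. Hence
\[
  \E|\vartheta Z|^{2p}\lesssim\zeta\delta\,\E|\vartheta Z|^{2p-1}
  +\zeta^2\delta\,\E|\vartheta Z|^{2p-2}+O(N^{-\infty}).
\]
H\"older's inequality gives $(\E|\vartheta Z|^{2p})^{1/2p}\lesssim\zeta\sqrt\delta$
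for every fixed $p$. Markov's inequality finishes the proof.
\end{proof}

Our first application says that local averages of the intensity of a column of
$R$ obey the bound predicted by the diagonal approximation.

\begin{lemma}\label{lem:intensity}
Let $X\ge0$ be independent of $g$, with $\Tr X\le2$, $\|X\|_*\lesssim1$ and
$\|X\|_2\lesssim\sigma\le1$. Let $u=Re_y$. Then w.o.p.\ on $\Omega_3$,
\[
  \ip u{Xu}\le(\tr X)\|u\|^2+N^{C\alpha}\La^2(\sigma^{1/12}+\La^{1/2}).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dephase}, all the matrices $\cE^tX$ satisfy the hypotheses,
uniformly in $t$. It suffices to show that
\begin{equation}\label{eq:step}
  Z=\ip u{(X-|z|^2\cE X)u}\quad\text{satisfies}\quad
  |Z|\lesssim\La^2(\sigma^{1/12}+\La^{1/2}).
\end{equation}
Indeed, we can then iterate $T\lesssim1$ times and use (\ref{eq:mix}).

We begin with a remark on $X$. Suppose that a kernel $J\ge0$ satisfies
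$J\lesssim1$ and $\sup_w\int J(c+w,c)^2dc\lesssim1$. Use Cauchy--Schwarz where
$|x-x'|\le\sigma^{-2/3}$, and the bound on $\|X\|_*$ elsewhere. This gives
\begin{equation}\label{eq:XJ}
  \iint[X](x,x')J(x,x')\,dx\,dx'\lesssim\sigma^{1/3}.
\end{equation}
By Lemma~\ref{lem:short}, parts 1 and 2, this applies to $J=b^+$. It also
applies to $J(x,x')=k(x'-c)$. Thus $q(c)=\iint[X](x,x')k(x'-c)\,dx\,dx'$
satisfies $\|q\|_\infty\lesssim\sigma^{1/3}$ and $\|q\|_1\lesssim1$, and so
$\|q\|_2\lesssim\sigma^{1/6}$.

We apply Lemma~\ref{lem:stein} with $F=\ip{A'u}{XA'u}$, $\zeta=\La^2$ and
$\delta=\sigma^{1/6}+\La$. Here $\bar F=|z|^2\ip u{(\cE X)u}$. Since
$u-Au=A^Le_y$ and $[A^L]\lesssim\La^2$, we have
$|Z-F(g,g)+\bar F|\lesssim\La^3$. The bound on $\partial_cZ$ follows by
integrating (\ref{eq:dR}) against $[X]+[\cE X]$. This proves (i).

Next, $\partial_c'F=2\re\ip{A'u}{XB_c'A'u}$. By (\ref{eq:Bc}),
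$h\lesssim\La^2q$, which gives (ii).

For (iii), the derivative $\partial_c$ falls on one of the two copies of $u$.
By (\ref{eq:dR'}), the copy on the right contributes
\[
  \lesssim\La^2\int q(c)\bigl(\La+b^+(c,c)+b(c,y)\bigr)dc
  \lesssim\La^2(\La+\|q\|_2).
\]
The copy on the left contributes
\[
  \lesssim\La^2\iiint[X](x,x')k(x'-c)\bigl(\La+b^+(x,c)+b(c,y)\bigr)
  \lesssim\La^2(\La+\sigma^{1/3}+\|q\|_2),
\]
by (\ref{eq:XJ}). This proves (\ref{eq:step}).
\end{proof}

The second application passes from averages to single entries.

\begin{theorem}{\bf(Local law)}\label{thm:local}
W.o.p., $\sup[R]\le\La$ for all $|z|\le1-\eta$.
\end{theorem}

\begin{proof}
Fix $z,x,y$ and let $u=Re_y$. From $(1-|z|^2)G^*G=G+G^*-I$ we obtain, on
$\Omega_3$,
\begin{equation}\label{eq:ward}
  \|u\|^2/N\lesssim(N\eta)^{-1}=\La^{9/4}.
\end{equation}
We apply Lemma~\ref{lem:stein} with
\[
  Z=\ip{e_x}u,\qquad F=\ip{e_x}{A^mA'u},\qquad
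  \zeta=\La,\qquad\delta=\La^{1/48},\qquad a=2 .
\]
By Lemma~\ref{lem:dephase}, $\bar F=O(N^{-\infty})$. Also
$|Z-F(g,g)|\le\sum_{t=L}^{L+m}[A^t]\lesssim\La^2$. Together with (\ref{eq:dR})
this gives (i).

For (ii), we have
\[
  h(c)=|\ip{e_x}{A^mB_c'A'u}|
  \lesssim b_m(x,c)\int b_1(c,c')\,|\ip{e_{c'}}u|\,dc' .
\]
Hence $\La\|h\|_1\lesssim\La^2\mu^{m/2}\lesssim\La^{3/2}$. Using
$b_m\lesssim\mu^{-m/2}$ and Cauchy--Schwarz, we also get
\[
  \|h\|_2^2\lesssim\int p(c)|\ip{e_c}u|^2dc=\ip u{Xu},\qquad
  X=\int p(c)\Pi_c\,dc,
\]
where $p=\mu^{-(m+1)/2}b_{m+1}(x,\cdot)$. This is a probability density that
does not depend on $g$, and $p\lesssim\La$. Lemma~\ref{lem:intensity}
therefore applies with $\sigma=\La^{1/2}$. With (\ref{eq:ward}) it gives
$\|h\|_2^2\lesssim\La^{2+1/24}$, as required.

For (iii), suppose first that $\partial_c$ falls on $u$. By (\ref{eq:dR'}) and
Lemma~\ref{lem:short}, the contribution is
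\[
  \lesssim\La\int b_m(x,c)\bigl(\La+b^+(c,c)+b(c,y)\bigr)dc
  \lesssim\La\bigl(\La\mu^{m/2}+\mu^{-m/2}\bigr)\lesssim\La^{3/2}.
\]
If it falls on $A^m$, we obtain the terms $\ip{e_x}{A^{m-t}B_cA^tB_c'A'u}$ with
$1\le t\le m$. They contribute
$\lesssim\La\sum_t\int b_{m-t}(x,c)b_t(c,c)\,dc\lesssim\La^{3/2}$.

It follows that $\sup[R]\lesssim\La^{1+1/96}$ w.o.p.\ on $\Omega_2$. If $C_1$
is large, this is less than $\La/2$. Taking a net of values of $z$, we see that
w.o.p.\ the continuous function $z\mapsto\sup[R]$ takes no value in
$[\La,3\La/2]$ on the disc $|z|\le1-\eta$. It vanishes at $z=0$, and the
theorem follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quantum variance of an observable}

Let $\psi_j$ be orthonormal eigenvectors of $U$, with eigenphases $\theta_j$.
Distances between phases are measured on the circle. Estimate (\ref{eq:E3})
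below is the analogue of a bound on the majorant $K(n,T)$ of \cite{BKS} at the
time $T=1/\eta$, summed over many observables.

\begin{lemma}\label{lem:three}
With $\La$ and $\eta$ as in (\ref{eq:par}), w.o.p.
\begin{gather}
  |\tr G-1|\le2\La\qquad\text{for }|z|\le1-\eta,\label{eq:E1}\\
  \sum_{\theta_j\in J}|\ip{e_x}{\psi_j}|^2\lesssim|J|
  \qquad\text{for all $x$ and all arcs with }|J|\ge\eta,\label{eq:E2}\\
  \frac1N\sum_{0<|l|\le N^{1/3}}\ \sum_{i,j}
  \frac{\eta\,|\ip{\psi_i}{T_l\psi_j}|^2}{|\theta_i-\theta_j|+\eta}
  \lesssim\La^{1/4}.\label{eq:E3}
\end{gather}
\end{lemma}

\begin{proof}
Theorem~\ref{thm:local} gives $|\tr R|\le\La$, and Lemma~\ref{lem:short} gives
$|\tr A^t|\lesssim\mu^{t/2}/N$ for $1\le t<L$. This proves (\ref{eq:E1}). The
quantity $\ip{e_x}{(G+G^*-I)e_x}$ is the Poisson integral of the spectral
measure of $e_x$. It is $O(L)$, which proves (\ref{eq:E2}).

Let $p$ be the periodized Gaussian probability density on $\T_N$ with
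$\int p(x)e^{2\pi il\cdot x/\sqrt N}dx=e^{-|l|^2/N^{2/3}}$. Then
$p\le CN^{-1/3}$. By (\ref{eq:coh}),
\begin{equation}\label{eq:sum}
  \iint p(x-y)[G]^2\,dx\,dy=\sum_{l\in\Z^2}w_l\tr(T_l^*GT_lG^*),\qquad
  w_l=e^{-|l|^2/N^{2/3}-\pi|l|^2/N}.
\end{equation}
Average over the circle $|z|=1-\omega$, where $\eta\le\omega\le1/2$. On the
left, $[G]^2$ may then be replaced by $\sum_{t<L}[A^t]^2+[R]^2$. The short
times contribute $O(LN^{2/3})$. For $R$, apply Lemma~\ref{lem:intensity} to
$X=\int p(x-y)\Pi_x\,dx$ with $\sigma=N^{-1/6}$, and integrate over $y$. This
contribution is at most $\tr GG^*+N^{1+C\alpha}\La^{5/2}$.

On the right of (\ref{eq:sum}), the term $l=0$ is $\tr GG^*$ and cancels. For
every other $l$, the real part of the averaged trace is
\[
  \frac1N\sum_{i,j}\re\frac{|\ip{\psi_i}{T_l\psi_j}|^2}
  {1-|z|^2e^{i(\theta_i-\theta_j)}}
  \ge\frac cN\sum_{i,j}
  \frac{\omega\,|\ip{\psi_i}{T_l\psi_j}|^2}{\omega^2+|\theta_i-\theta_j|^2}\ge0 .
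\]
Keep the terms with $|l|\le N^{1/3}$ and sum over dyadic $\omega$. Since
$N\La^{5/2}=\La^{1/4}/\eta$, we obtain (\ref{eq:E3}).
\end{proof}

\begin{theorem}{\bf(Eigenvectors)}\label{thm:vectors}
Let $\alpha$ be small enough. For almost every realization satisfying
Condition~\ref{cond:small} and all large $N$, every orthonormal eigenbasis of
$U_N$ satisfies
\[
  \max_{j,x}N|\ip{e_x}{\psi_j}|^2\le N^{C\alpha},\qquad
  \frac1N\sum_j\bigl|\ip{\psi_j}{\Op(f)\psi_j}-\hat f(0)\bigr|^2\le C_fN^{-c}
\]
for all smooth $f$. Here $C,c>0$ are absolute constants.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:rough} and \ref{lem:mix} and the Borel--Cantelli lemma, the
conclusions of Lemma~\ref{lem:three} hold for $U_N$ for all large $N$. Use
(\ref{eq:E2}) with $\kappa=C_1\alpha$, and the terms $i=j$ of (\ref{eq:E3})
with $\kappa=10^{-3}$. The Fourier modes of $f$ with $|l|>N^{1/3}$ are
negligible.
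\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Completion of the proof of universality}

We use the complex Hermitian version of \cite[Theorem 2.2]{LSY}, in the
following special case.

\begin{theorem}{\bf(Landon, Sosoe and Yau)}\label{thm:LSY}
Fix $0<a<a'<1/4$ and let $\tau=N^{-1+a'}$. Let $K$ be a deterministic Hermitian
matrix with $\|K\|\le N^C$ and
\[
  c\le\im\tr(K-\zeta)^{-1}\le C\qquad\text{for }
  |\re\zeta|\le N^{-1/4},\quad N^{-1+a}\le\im\zeta\le10 .
\]
Let $Y_{\rm GUE}$ be a GUE matrix with entries of variance $\tau/N$. Then at
any energy $|E|\le\frac12N^{-1/4}$, the local correlation functions of
$K+Y_{\rm GUE}$ converge to those of the sine process. The rescaling uses the
density at $E$ of the free convolution of the spectral distribution of $K$
with the semicircle law of variance $\tau$.
\end{theorem}

Put $\kappa_1=10^{-3}$ and $\kappa_2=10^{-6}$, and let $\eta_1,\eta_2$ be the
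corresponding values of $\eta$. Set
\[
  \tau=N^{-1+3\kappa_2},\qquad\eta_3=N^{-1+4\kappa_2},\qquad\text{so that}\quad
  \eta_2\ll\tau\ll\eta_3\ll\eta_1 .
\]
Choose $j_1$ with $2^{j_1}\asymp N^{7/10}$. Let $Y=\sum_n\sigma_ng_nT_n$ be
distributed as a multiple of $V_{j_1}$, normalized by $\sum\sigma_n^2=\tau$. By
(\ref{eq:tropp}), $\|Y\|\le N^{-0.49}$ w.o.p.

\begin{lemma}\label{lem:compare}
Let $U_0$ be a deterministic sequence of unitary matrices satisfying
(\ref{eq:E1}) and (\ref{eq:E2}) with $\kappa=\kappa_2$, and (\ref{eq:E3}) with
$\kappa=\kappa_1$. Then $\E P_f(e^{iY}U_0)\to P_f^{\rm CUE}$ for every bounded
continuous $f$.
\end{lemma}

\begin{proof}
Let $\theta$ be uniform on the circle and $E$ uniform in $[-\eta_1,\eta_1]$,
independently of each other and of $Y$. The periodically extended eigenphases
of $e^{iY}U_0$, centred at $\theta+E$ and multiplied by $N/2\pi$, form a
stationary point process of intensity one. We show that it converges in law to
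the sine process. The intensities are equal, so the point counts are then
uniformly integrable and the Palm distributions converge too. This is the
assertion of the lemma.

\emph{Step 1: a Hermitian problem.} Write $\mathcal C(B)=(2+iB)(2-iB)^{-1}$ and
define $K$ by $\mathcal C(K)=e^{-i\theta}U_0$. We may replace $e^{iY}$ by
$\mathcal C(Y)$, at a cost $O(\|Y\|^3)=o(1/N)$. Now $e^{ix}$ is an eigenvalue of
$\mathcal C(Y)\mathcal C(K)$ exactly when
$K+Y-2\tan(x/2)(I-YK/4)$ is singular. Equivalently, $\frac12\cot(x/2)$ is an
eigenvalue of
\[
  (I+Y^2/4)^{1/2}(K+Y)^{-1}(I+Y^2/4)^{1/2}-Y/4 .
\]
By the min-max principle these eigenvalues are
$(1+O(\|Y\|^2))/\lambda_j+O(\|Y\|)$, where $\lambda_j$ are the eigenvalues of
$K+Y$. So in $[-2\eta_1,2\eta_1]$ the phases $x$ agree with the $\lambda_j$ up
to $o(1/N)$. We interpolate by
\[
  K_\rho=K+Y_\rho,\qquad Y_\rho=\sqrt{1-\rho}\,Y+\sqrt\rho\,Y_{\rm GUE}.
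\]

\emph{Step 2: the endpoint $\rho=1$.} With $\tilde U=\mathcal C(K)$ and
$w=(2i+\bar\zeta)/(2i-\bar\zeta)$, we have
$(K-\bar\zeta)^{-1}=(2i-\bar\zeta)^{-1}(I+\tilde U)(I-w\tilde U)^{-1}$. Hence
(\ref{eq:E1}) and the Schwarz lemma give
\[
  \tr(K-\zeta)^{-1}=-\frac{1+o(1)}{\zeta+2i}\qquad
  \text{for }|\re\zeta|\le1,\quad2\eta_2\le\im\zeta\le10 .
\]
Also $\|K\|\le N^3$ outside a set of $\theta$ of measure $o(1)$. The Stieltjes
transform of the free convolution is the unique solution in the upper
half-plane of $s=\tr(K-\zeta-\tau s)^{-1}$. For $\zeta=o(1)$, the right-hand
side maps the disc $|s-i/2|\le1/4$ into an $o(1)$ neighbourhood of $i/2$. The
density at $E$ is therefore $1/2\pi+o(1)$. By Theorem~\ref{thm:LSY}, the
rescaled spectrum of $K_1$ converges to the sine process.

\emph{Step 3: the covariance.} For any matrix $B$,
\begin{equation}\label{eq:cov}
  \E\,YBY=\tau\sum_{l\bmod N}\hat\sigma_l\tr(T_l^*B)\,T_l,\qquad
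  \hat\sigma_l=\tau^{-1}\sum_n\sigma_n^2e^{2\pi i\,n\wedge l/N}.
\end{equation}
Here $|\hat\sigma_l|\le\hat\sigma_0=1$. For $Y_{\rm GUE}$ only the term $l=0$
is present. By Poisson summation, up to $O(N^{-\infty})$, $\hat\sigma_l$ is a
bounded multiple of a fixed Schwartz function of $2^{j_1}l/N$. The terms with
$|l|>N^{1/3}$ are thus negligible.

By (\ref{eq:coh}), the right-hand side of (\ref{eq:cov}) is, up to a negligible
error, $\tau\iint p(x-y)\ip{e_y}{Be_y}\Pi_x\,dx\,dy$. The Fourier multiplier of
$p$ is $\hat\sigma_l$ times a smooth truncation of $e^{\pi|l|^2/N}$ at
$|l|\sim N^{1/3}$. Both factors have kernels bounded in $L^1$. Therefore
\begin{equation}\label{eq:covnorm}
  \|\E\,Y_\rho BY_\rho\|\le C\tau\sup_x[B](x,x)+O(N^{-\infty})\|B\| .
\end{equation}

\emph{Step 4: bounds along the interpolation.} Let
$\Gamma(\zeta)=|K-\zeta|^{-1}$, with $|\re\zeta|\le1$ and $\im\zeta\ge\eta_3$.
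By (\ref{eq:E2}), $[\Gamma](x,x)\lesssim1$. By (\ref{eq:tropp}) and
(\ref{eq:covnorm}), w.o.p.\
$\|\Gamma^{1/2}Y_\rho\Gamma^{1/2}\|\lesssim(\tau/\eta_3)^{1/2}$, which is less
than $1/2$. This bound persists when $\im\zeta$ is increased. The matrix
$\Gamma^{1/2}(K-\zeta)\Gamma^{1/2}$ is unitary, so
\begin{equation}\label{eq:dom}
  \im(K_\rho-\zeta)^{-1}\le2\Gamma(\zeta)
\end{equation}
as operators. Integrating over $\zeta=E+i\omega$, $\omega\ge\eta_3$, against
$d\omega/\omega$ gives
\begin{equation}\label{eq:abs}
  \ip{e_x}{|K_\rho-E-i\eta_3|^{-1}e_x}\lesssim1 .
\end{equation}

Let $\lambda_i$ and $u_i$ now be the eigenvalues and eigenvectors of $K_\rho$.
Write $T^l_{ij}=\ip{u_i}{T_lu_j}$ and
\[
  q_{ij}^2=\sum_{0<|l|\le N^{1/3}}|T^l_{ij}|^2,\qquad
  \cQ=\frac1{N\eta_1}\sum_{|\lambda_i|,|\lambda_j|\le2\eta_1}q_{ij}^2 .
\]
By (\ref{eq:dom}), the spectral projector of $K_\rho$ on $[-2\eta_1,2\eta_1]$ is
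at most $10\eta_1\Gamma(i\eta_1)$. Its rank is therefore $\lesssim N\eta_1$, and
$\cQ\le100\eta_1\sum_l\tr(\Gamma T_l\Gamma T_l^*)$ with $\Gamma=\Gamma(i\eta_1)$.
Compute this trace in the eigenbasis of $U_0$ and average over $\theta$, using
\[
  \int\frac{d\theta}{(|\theta_i-\theta|+\eta_1)(|\theta_j-\theta|+\eta_1)}
  \le\frac{C\log N}{|\theta_i-\theta_j|+\eta_1}.
\]
Then (\ref{eq:E3}) gives $\E\cQ\lesssim N^{-\kappa_1/4}$.

\emph{Step 5: comparison.} Let $\varphi$ be real, smooth and supported in
$[-C_2,C_2]$. Put $x_i=N(\lambda_i-E)$ and $\mathcal N=\sum_i\varphi(x_i)$. The
first and second derivatives of $\mathcal N$ in a Hermitian direction $B$ are
\[
  N\sum_i\varphi'(x_i)B_{ii},\qquad N^2\sum_{i,j}c_{ij}|B_{ij}|^2,\qquad
  c_{ij}=\frac{\varphi'(x_i)-\varphi'(x_j)}{x_i-x_j},
\]
with $c_{ij}=\varphi''(x_i)$ if $x_i=x_j$. If $B$ is an independent copy of $Y$,
then by (\ref{eq:cov})
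\[
  \E B_{ii}B_{jj}=\frac\tau N\sum_l\hat\sigma_l|T^l_{ij}|^2,\qquad
  \E|B_{ij}|^2=\frac\tau N\sum_l\hat\sigma_lT^l_{ii}\overline{T^l_{jj}} .
\]
In the Gaussian interpolation formula the terms $l=0$ cancel against the GUE.
Since $c_{ij}=0$ unless $|x_i|\le C_2$ or $|x_j|\le C_2$, we obtain, up to a
negligible error,
\begin{equation}\label{eq:deriv}
  \Bigl|\frac d{d\rho}\E e^{i\mathcal N}\Bigr|\le CN\tau\,\E
  \sum_{|x_i|\le C_2}\Bigl(\sum_{|x_j|\le C_2}q_{ij}^2
  +q_{ii}\sup_B\Bigl(\sum_{|l|\le N^{1/3}}|\Tr T_lB|^2\Bigr)^{1/2}\Bigr).
\end{equation}
The supremum is over $B=\sum_jc_ju_ju_j^*$ with $|c_j|\le\langle x_j\rangle^{-1}$.
We have $\langle x_j\rangle^{-1}\le\eta_3|\lambda_j-E-i\eta_3|^{-1}$, so
(\ref{eq:abs}) gives $[B](x,x)\lesssim\eta_3$. By (\ref{eq:coh}) and Parseval's
identity, the supremum is $\lesssim N\eta_3$.

For each $i$, the condition $|x_i|\le C_2$ forces $|\lambda_i|\le2\eta_1$ and
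has probability $O(1/N\eta_1)$ with respect to $E$. By Cauchy--Schwarz, the
right-hand side of (\ref{eq:deriv}) is therefore
\[
  \lesssim N\tau\bigl(\E\cQ+N\eta_3(\E\cQ)^{1/2}\bigr)
  \lesssim N^{7\kappa_2-\kappa_1/8}.
\]
This tends to zero if $\alpha$ is small. The rescaled spectra of $K_0$ and
$K_1$ thus have the same limit law.
\end{proof}

It remains to find $Y$ inside $U_N$ and to remove the expectation.

\begin{theorem}{\bf(Universality)}\label{thm:main}
There is an absolute constant $\alpha_0>0$ such that for every
$0<\alpha\le\alpha_0$ and every $M$ as in Section 2 there is $\eps_0>0$ with
the following property. For almost every realization satisfying
Condition~\ref{cond:small}, the map $\Phi$ is an area-preserving Anosov
diffeomorphism, and its quantizations satisfy
\[
  \lim_{N\to\infty}P_f(U_N)=P_f^{\rm CUE}
\]
for all $r\ge1$ and all bounded continuous $f:\R^r\to\R$.
\end{theorem}

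\begin{proof}
It suffices to treat each of countably many bounded Lipschitz functions $f$.
Along a path $e^{isB}U$ the eigenphases move with velocities
$\ip{\psi_j}{B\psi_j}$, whose absolute values sum to at most $\sqrt N\|B\|_2$.
Hence for any unitary $U,U'$,
\begin{equation}\label{eq:lip}
  |P_f(U)-P_f(U')|\le C_f\sqrt N\|U-U'\|_2\le C_fN\|U-U'\| .
\end{equation}

We have $\E V_{j_1}^2\asymp N^{-0.8-1.4\alpha}I$, which is much larger than
$\tau I$. On an enlarged probability space we can therefore write
$-V_{j_1}=V'+Y$, with $V'$ and $Y$ independent and distributed as multiples of
$V_{j_1}$. W.o.p.\ both have norm at most $N^{-0.39}$, and then
\[
  e^{-iV_{j_1}}=e^{iV'/2}e^{iY}e^{iV'/2}+O(N^{-1.17}).
\]
Write $U_N=U_>e^{-iV_{j_1}}U_<$. Up to this error, $U_N$ is unitarily
equivalent to $e^{iY}U_0$, where $U_0=e^{iV'/2}U_<U_>e^{iV'/2}$. By
(\ref{eq:lip}), $P_f(U_N)=P_f(e^{iY}U_0)+o(1)$.

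The matrix $U_0$ is independent of $Y$. By Lemma~\ref{lem:rough} it has the
form (\ref{eq:U}), with $S_-=U_>e^{iV'/2}$. By Lemmas~\ref{lem:mix} and
\ref{lem:three} and the Borel--Cantelli lemma, almost surely it satisfies the
hypotheses of Lemma~\ref{lem:compare} for all large $N$. So the average of
$P_f(e^{iY}U_0)$ over $Y$ tends almost surely to $P_f^{\rm CUE}$.

Finally, the $T_n$ occurring in $Y$ are orthogonal and have $\|T_n\|_2=\sqrt N$.
By (\ref{eq:lip}), $P_f(e^{iY}U_0)$ is a Lipschitz function of the Gaussian
coefficients of $Y$, with constant at most
\[
  C_fN\max_n|\sigma_n|\le C_fN\sqrt\tau\,2^{-j_1}\le N^{-1/6}.
\]
By Gaussian concentration it is w.o.p.\ within $N^{-1/7}$ of its average over
$Y$. Another application of the Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{remark}
With positive probability the random part of the Hamiltonian is as small as we
please. Thus every smooth map $\phi_0\circ M$ with $\|H_0\|_{C^2}<\eps_0$ is a
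limit in $C^{1+\alpha'}$, $\alpha'<\alpha$, of Anosov maps satisfying
(\ref{eq:main}). This includes $M$ itself, for which (\ref{eq:main}) is false
\cite{Kea}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Discussion}

Theorem~\ref{thm:main} concerns individual classical systems and the full
sequence of values of Planck's constant. Classical chaos enters the proof
twice. Hyperbolicity disperses wave packets and isolates periodic orbits
(Lemma~\ref{lem:short}), and mixing makes the diagonal approximation relax
(Lemma~\ref{lem:mix}).

The theorem does not settle the conjecture for smooth maps, and it does not
exhibit a particular map. Each use of the local derivative $\partial_c$ costs a
power of the width $d$ of a region with a common phase. The width $d$ is a
small power of $N$ only because the Hamiltonian is barely more regular than
$C^2$. For smooth maps one would need an argument that works with far fewer
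independent phases than Planck cells.

Section 8 also uses Fourier modes of order $N^{7/10}$. Weyl quantization retains
these modes, whereas anti-Wick quantization suppresses them, so the last step
would have to be changed for that quantization. Finally, our maps have no
time-reversal symmetry. For reversible maps one expects the statistics of the
orthogonal ensemble, and a proof would have to account for the pairing of each
trajectory with its reverse in Lemma~\ref{lem:intensity}.

\end{document}
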